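\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{section}

\newcommand\M{\mathscr M_g}
\newcommand\Mb{\overline{\mathscr M}_g}
\newcommand\Zb{\overline Z}
\newcommand\OO{\mathscr O}
\newcommand\ZZ{\mathbb Z}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
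\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\spz{sp}

\title{Royden's theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli stack of smooth curves of genus $g\geq 3$ has no nontrivial \'etale correspondences in any positive characteristic. The main step is to show that all of its finite \'etale covers are tame at the boundary, which also implies that the coarse moduli space is simply connected.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns finite \'etale covers of the moduli stack of curves in characteristic $p$. We show that such a cover, viewed as an abstract variety or stack, determines its family of curves. Over the complex numbers this is a form of Royden's theorem on automorphisms of Teichm\"uller space.

We fix an algebraically closed field $k$ of characteristic $p>0$ and an integer $g\geq 3$. Let $\M\subset\Mb$ be the stacks of smooth and of stable curves of genus $g$ over $k$, and let $M_g$ be the coarse space of $\M$. Let $\Mod_g$ be the mapping class group of a closed surface of genus $g$. A \emph{cover} is a representable finite \'etale morphism.

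\begin{definition}
An \emph{\'etale correspondence} on $\M$ is a connected Deligne--Mumford stack $Z$ over $k$ with two covers $f_1,f_2:Z\to\M$ over $k$. It is \emph{trivial} if $f_1\simeq f_2$, that is, if the two families of curves on $Z$ are isomorphic.
\end{definition}

Royden \cite{Roy} proved that every holomorphic automorphism of Teichm\"uller space comes from $\Mod_g$. As Mochizuki explains in \cite{Moc98}, it follows that every \'etale correspondence on $\M$ is trivial in characteristic $0$. Ivanov \cite{Iva} gave another proof of Royden's theorem, using the curve complex. Both proofs are transcendental.

In positive characteristic, the known results concern the compactification. Following work of Gibney--Keel--Morrison \cite{GKM} and Massarenti \cite{Mas}, Fantechi and Massarenti \cite{FM} computed the automorphisms of the moduli spaces of stable curves when $p\neq 2$. This says nothing about covers. It does not even determine the automorphisms of $M_g$, which are not known in advance to extend to the boundary. There are also two obstacles to lifting a correspondence to characteristic $0$: the covers might be wildly ramified at the boundary, and the lifts of $Z$ given by $f_1$ and $f_2$ might differ. So the following question remains.

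\begin{question}
Does Royden's theorem hold in characteristic $p$? That is, is every \'etale correspondence on $\M$ trivial?
\end{question}

We answer it affirmatively, with no restriction on $p$ or on the degrees of the covers.

\begin{theorem}\label{thm:royden}
Let $k$ be algebraically closed of characteristic $p>0$ and let $g\geq3$. Every \'etale correspondence on $\M$ is trivial.
\end{theorem}

In \S\ref{ss:proof-royden} we deduce this from the next result, which removes the first obstacle.

\begin{theorem}\label{thm:tame}
Under the same hypotheses, every cover of $\M$ is tamely ramified along the boundary of $\Mb$. Consequently the full \'etale fundamental group $\pi_1(\M)$ is a quotient of the profinite completion of $\Mod_g$.
\end{theorem}

\begin{corollary}\label{cor:main}
In every positive characteristic, the following hold.
\begin{enumerate}
\item For $g\geq 3$ and $N\geq3$ prime to $p$, the variety $M_g[N]$ of curves with symplectic level $N$ structure has automorphism group $\Sp_{2g}(\ZZ/N\ZZ)$.
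\item For $g\geq4$, the variety $M_g$ has no nontrivial automorphism.
\item For $g\geq 3$, the variety $M_g$ is simply connected.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:tame} fails in genus $2$, since $M_2$ is affine and has many Artin--Schreier covers. Our proof also leaves the pointed case unresolved.

\begin{question}
For $g\geq3$ and all $n$, is every cover of $\mathscr M_{g,n}$ tame along the boundary?
\end{question}

\subsection{Idea of the proofs}
To prove Theorem \ref{thm:tame}, we take a formal arc transverse to the boundary. Sliding a branch of the node along its component gives a complete curve in the boundary, on which the normal bundle is negative. In characteristic $p$, the obstructions to carrying the arc along this curve die after a finite base change. If the cover were wild, the leading coefficient of its different would then be a nonzero section of a negative line bundle. This coefficient is an elementary version of the refined ramification invariants of Kato \cite{Kat} and Saito \cite{Sai}. For the general principle of testing tameness on curves, see \cite{KS}.

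For Theorem \ref{thm:royden} we do not lift the correspondence. Tameness shows that $f_1$ and $f_2$ give the same compactification of $Z$, and the Hodge bundle identifies the boundary strata of bounding pairs. The monodromy of the second family is therefore trivial on a finite index subgroup of the Torelli group of the first. Superrigidity and the Tate conjecture make the two Jacobians isogenous. Finally, degenerating to curves with an elliptic tail shows that the isogeny can be taken to be an isomorphism. In characteristic $0$, Farb \cite{Far} uses monodromy to recognize the period map, and Bardelli and Pirola \cite{BP} use degeneration to control isogenies of Jacobians.

\subsection{Overview}
Section \ref{sec:review} collects the results we quote. In Section \ref{sec:reduction} we deduce Theorem \ref{thm:royden} and Corollary \ref{cor:main} from Theorem \ref{thm:tame}. Section \ref{sec:bundle} treats covers of a punctured negative line bundle, and we use it to prove Theorem \ref{thm:tame} in Section \ref{sec:arcs}. The last two sections do not depend on Section \ref{sec:reduction}.

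\section{Review of tame covers and monodromy}\label{sec:review}

A node of a stable curve has \emph{type $0$} if it is nonseparating. It has \emph{type $h$}, for $1\leq h\leq g/2$, if it separates the curve into pieces of genera $h$ and $g-h$. We write $\Delta=\sum_h\Delta_h$ for the boundary of $\Mb$.

\begin{definition}
Let $\kappa$ be a field of characteristic $p$. A finite \'etale $\kappa((t))$-algebra is \emph{tame} if the inertia group acts on its geometric points through a quotient of order prime to $p$. A cover of $\M$ is \emph{tame along $\Delta_h$} if, on \'etale charts of $\Mb$, it is tame over the completed function field at each generic point of $\Delta_h$.
\end{definition}

\begin{remark}\label{rem:residue}
The union of the fields $\kappa'((t))$, for $\kappa'/\kappa$ finite, is henselian and dense in $\overline\kappa((t))$. It is purely inseparable over the maximal unramified extension of $\kappa((t))$. So the absolute Galois group of $\overline\kappa((t))$ is the inertia group of $\kappa((t))$, and tameness can be tested after any algebraic extension of $\kappa$. It also follows that, after a finite extension of $\kappa$, any finite \'etale $\kappa((t))$-algebra has the form $\prod_i\kappa((s_i))$, with $t\in s_i\kappa[[s_i]]$ in the $i$th factor.
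\end{remark}

We use Abhyankar's lemma \cite[XIII, 5.2]{SGA1} in the following form. Let $R$ be a strictly henselian regular local ring of residue characteristic $p$, and let $q_1,\dots,q_r$ be part of a regular system of parameters. Suppose a cover of $\Spec R[1/q_1\cdots q_r]$ is tame along each divisor $q_j=0$, with ramification indices dividing an integer $m$ prime to $p$. Then it is trivialized by adjoining all the $q_j^{1/m}$.

In particular, let $C$ be a stable curve over $k$ with $r$ nodes, and let $q_1,\dots,q_r$ be their smoothing parameters in the versal deformation of $C$. After choosing roots of unity, we get an \emph{inertia homomorphism} $\prod_{\ell\neq p}\ZZ_\ell^r\to\pi_1^t(\M)$, defined up to conjugation. Here $\pi_1^t(\M)$ classifies covers that are tame along $\Delta$. The following is a standard form of Grothendieck's specialization theorem.

\begin{proposition}\label{prop:sp}
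Lifting tame covers to characteristic $0$ gives a homomorphism $\spz:\Mod_g\to\pi_1^t(\M)$ with dense image. For $\ell\neq p$, the resulting action of $\Mod_g$ on the $\ell$-adic Tate module of the universal Jacobian is the standard symplectic representation.

Let $\gamma_1,\dots,\gamma_r$ be disjoint, essential, pairwise nonisotopic simple closed curves. Then the images of the Dehn twists $T_{\gamma_j}$ are the images of the basis vectors under an inertia homomorphism at a stable curve whose topological type is obtained by pinching the $\gamma_j$.
\end{proposition}

\begin{proof}
Let $W$ be the Witt ring of $k$ and let $m$ be prime to $p$. Taking $m$th roots of all boundary branches of $\overline{\mathscr M}_{g,W}$ gives a smooth proper Deligne--Mumford stack over $W$; see \cite{Ols07}. Covers of its special fiber correspond to covers of $\M$ that are tame with ramification indices dividing $m$. By Grothendieck's existence theorem for stacks \cite{Ols05} they lift uniquely to $W$. Connected covers have geometrically connected generic fibers, since the lifts are smooth and proper. In characteristic $0$ the geometric fundamental group of the moduli stack is the profinite completion of $\Mod_g$ \cite{Oda}. This gives $\spz$. The assertion on Tate modules holds because level covers are defined over $W$.

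For the last assertion, choose a stable curve over $W$ with both fibers of the given topological type. Abhyankar's lemma on its versal deformation identifies the prime-to-$p$ inertia groups in the two characteristics. In characteristic $0$ the basis vectors are the Dehn twists.
\end{proof}

\subsection{Quoted results}\label{ss:quoted}
We also need the following theorems.
\begin{enumerate}
\item[(a)] For a prime $\ell\geq3$ different from $p$, the normalization of $\Mb$ in $M_g[\ell]$ is a projective scheme \cite[2.24]{dJ}. A curve over a discretely valued field of characteristic $p$ has stable reduction if its Jacobian has constant $\ell$-torsion \cite{DM,SGA7}.
\item[(b)] Suppose a family of smooth curves of genus $g$ on the interior of a log regular scheme extends to a stable curve at each generic point of the boundary. Then it extends to a stable curve on the whole scheme \cite[Theorem A]{Moc99}; see also \cite{dJO}.
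\item[(c)] The canonical bundle of $\M$ is $\lambda^{13}$, where $\lambda$ is the determinant of the Hodge bundle \cite[Theorem 5.10]{Mum}. There is a morphism $\tau:\Mb\to A_g^*$ to the Satake compactification, sending a curve to the Jacobian of its normalization. A power of $\lambda$ is the pullback under $\tau$ of an ample line bundle \cite[V.2]{FC}.
\item[(d)] The generic Jacobian of genus $h\geq1$ is ordinary. Its geometric monodromy group is $\Sp_{2h}(\ZZ_\ell)$ on the $\ell$-adic Tate module for $\ell\neq p$ \cite[\S5]{DM}, and $\GL_h(\ZZ_p)$ on the \'etale $p$-adic Tate module \cite{Eke}. In particular its geometric endomorphism ring is $\ZZ$.
\item[(e)] For $g\geq3$, two homologous nonseparating simple closed curves are joined by a sequence of curves in the same homology class, each disjoint from the next \cite{Put}.
\item[(f)] For $g\geq2$, a finite dimensional representation in characteristic $0$ of a finite index subgroup of $\Sp_{2g}(\ZZ)$ agrees, on a smaller finite index subgroup, with an algebraic representation of $\Sp_{2g}$ \cite[\S16]{BMS}, \cite[Chapter VIII]{Mar}.
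\item[(g)] Let $A_1,A_2$ be abelian varieties over a finitely generated field of characteristic $p$, and let $\ell\neq p$. Then $\Hom(A_1,A_2)\otimes\ZZ_\ell$ is the group of Galois equivariant maps $T_\ell A_1\to T_\ell A_2$. This is due to Tate, Zarhin and Mori; see \cite[Chapter XII]{MB}.
\end{enumerate}

\section{The reduction to tameness}\label{sec:reduction}

In this section we assume Theorem \ref{thm:tame}, so that $\pi_1(\M)=\pi_1^t(\M)$.

\begin{notation}
Let $(Z,f_1,f_2)$ be an \'etale correspondence. Write $C_1,C_2$ for the two families of curves and $J_1,J_2$ for their Jacobians. Our goal is to show that their geometric generic fibers are isomorphic, so we may replace $Z$ by any connected cover. Fix a prime $\ell\geq3$ different from $p$, and arrange that $J_1[\ell]$ and $J_2[\ell]$ are constant. Let $\Zb_i$ be the normalization of $\Mb$ in $f_i$. It is a projective scheme by \ref{ss:quoted}(a).
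\end{notation}

We first compare the two boundaries.

\begin{lemma}\label{lem:same}
The identity of $Z$ extends to an isomorphism $\Zb_1\simeq\Zb_2$. Write $\Zb$ for this scheme. At each geometric point $z$ of $\Zb$, the \'etale local branches of $\Zb\setminus Z$ are in bijection with the nodes of $C_{i,z}$, for both $i$. Each branch is the zero set of the smoothing parameter of the corresponding node.
\end{lemma}

\begin{proof}
By tameness and Abhyankar's lemma, $\Zb_i$ is \'etale locally a quotient of the cover obtained by taking $m$th roots of the smoothing parameters, by a subgroup of $\mu_m^r$. So $\Zb_i$ is log regular and its boundary branches are as described. By \ref{ss:quoted}(a) and (b), the family $C_2$ extends to a stable curve on $\Zb_1$. As $\Zb_1$ is normal, this gives a morphism $\Zb_1\to\Zb_2$ extending the identity. By symmetry it has an inverse.
\end{proof}

Put $\mu(0)=0$, $\mu(1)=1$, and $\mu(h)=3h-3$ for $h\geq2$. For a stable curve $C$, let $s(C)$ be the sum of $\mu(h)$ over the genera $h$ of the components of its normalization. By Torelli's theorem, $s(C)$ is the dimension of the image under $\tau$ of the stratum of curves with the same dual graph as $C$. If $C$ has exactly one node, then
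\begin{equation}\label{eq:s}
s(C)=\begin{cases}3g-5&\text{if the node has type }1,\\ 3g-6&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:s}
For every geometric point $z$ of $\Zb$, we have $s(C_{1,z})=s(C_{2,z})$.
\end{lemma}

\begin{proof}
Let $\lambda_i=f_i^*\lambda$ on $\Zb$. Both $\lambda_1^{13}$ and $\lambda_2^{13}$ restrict to the canonical bundle of $Z$. Hence $\lambda_2^{13}\simeq\lambda_1^{13}(-E)$ for a Cartier divisor $E$ supported on the boundary.

Let $\Zb\to Z_i^*$ be the Stein factorization of $\tau\circ f_i$. It is birational, and quasi-finite on $Z$, so it embeds $Z$ as an open subset of the normal variety $Z_i^*$. By \eqref{eq:s}, the complement has codimension at least $2$. For sufficiently divisible $n$, every section of $\lambda_1^{13n}$ over $Z$ therefore extends to $\Zb$. Since $\lambda_1^{13n}(-nE)\simeq\lambda_2^{13n}$ is globally generated, we get $E\geq0$. By symmetry $E=0$.

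It follows that the two contractions $\Zb\to Z_i^*$ coincide. Suppose $z$ lies on $r$ branches. Let $S$ be an irreducible component through $z$ of the locus of points lying on exactly $r$ branches. It has codimension $r$, so $f_i(S)$ is dense in the stratum containing $C_{i,z}$. Thus $s(C_{i,z})$ is the dimension of the image of $S$ in $Z_1^*=Z_2^*$.
\end{proof}

\begin{lemma}\label{lem:types}
The bijection between the nodes of $C_{1,z}$ and $C_{2,z}$ preserves nodes of type $0$ and nodes of type $1$. If $C_{1,z}$ consists of smooth curves of genera $1$ and $g-2$ meeting at two points, then $C_{2,z}$ also consists of two smooth curves meeting at two points.
\end{lemma}

\begin{proof}
The type of a node can be read at the generic point of the corresponding boundary divisor $D\subset\Zb$. Type $1$ is preserved by \eqref{eq:s} and Lemma \ref{lem:s}.

Suppose $D$ has type $0$ for $f_1$ and type $h\geq2$ for $f_2$. Since $D$ surjects onto $\Delta_0$ under $f_1$, it contains a point $z$ where $C_{1,z}$ is a smooth curve of genus $g-1$ with a nodal tail of genus $1$. Then $s(C_{1,z})=3g-6$. The curve $C_{2,z}$ has two nodes, of types $1$ and $h$. It is a chain of smooth curves of genera $1,a,b$, with $a\geq1$, $b\geq2$ and $a+b=g-1$. Thus
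\[
s(C_{2,z})\leq1+(3a-2)+(3b-3)=3g-7,
\]
a contradiction. By symmetry, type $0$ is preserved.

In the last assertion, $s(C_{1,z})=1+\mu(g-2)$, and $C_{2,z}$ has exactly two nodes, both of type $0$. If $C_{2,z}$ were irreducible, we would have $s(C_{2,z})=\mu(g-2)$.
\end{proof}

We now turn this information into an isogeny.

\begin{proposition}\label{prop:isogeny}
After replacing $Z$ by a connected cover, $J_1$ and $J_2$ are isogenous over $k(Z)$.
\end{proposition}

\begin{proof}
Regard $\pi_1(Z)$ as a subgroup of $\pi_1(\M)$ through $f_1$, and let $\Gamma\subset\Mod_g$ be its preimage under $\spz$. Let $\rho_i$ be the action of $\Gamma$ on $V_i=T_\ell J_i\otimes\mathbb Q_\ell$. Then $\rho_1$ is the standard representation. Since $f_2$ is a cover and $\Gamma$ has dense image in $\pi_1(Z)$, the image of $\rho_2$ is Zariski dense in $\Sp(V_2)$. Choose $N>0$ such that $\Gamma$ contains the $N$th power of every Dehn twist.

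Let $\gamma_1,\dots,\gamma_r$ be as in Proposition \ref{prop:sp}. The elements $T_{\gamma_j}^N$ map to inertia elements around the $r$ branches at a point $z\in\Zb$, where $C_{1,z}$ is obtained by pinching the $\gamma_j$. By Lemma \ref{lem:same}, corresponding smoothing parameters of $C_1$ and $C_2$ have proportional divisors. The Picard--Lefschetz formula for $C_2$ therefore gives
\[
\rho_2(T_{\gamma_j}^N)(x)=x+c_j\langle x,\delta_j\rangle\delta_j,\qquad c_j\neq0,
\]
where $\delta_j$ is the vanishing cycle of the $j$th node of $C_{2,z}$. This cycle is nonzero for a node of type $0$. For two smooth curves meeting at two points, the two cycles agree up to sign.

By Lemma \ref{lem:types}, for each nonseparating $\gamma$ the image of $\rho_2(T_\gamma^N)-1$ is a line $L_\gamma\subset V_2$. Moreover, $L_\gamma=L_{\gamma'}$ whenever $\gamma$ and $\gamma'$ together bound a subsurface of genus $1$. Any two disjoint, nonisotopic, homologous nonseparating curves bound a subsurface that can be cut into such pieces. So \ref{ss:quoted}(e) shows that $L_\gamma$ depends only on the homology class of $\gamma$.

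Let $I$ be the kernel of $\Gamma\to\Sp_{2g}(\ZZ)$. We have $\rho_2(\varphi)L_\gamma=L_{\varphi(\gamma)}$ for $\varphi\in\Gamma$, so $\rho_2(I)$ preserves a line. Its Zariski closure is thus a proper normal subgroup of $\Sp(V_2)$, and lies in $\{\pm1\}$. Since $J_2[\ell]$ is constant and $\ell$ is odd, $\rho_2(I)=1$. By \ref{ss:quoted}(f), $\rho_2$ agrees on a finite index subgroup of $\Gamma$ with a nontrivial algebraic representation of $\Sp_{2g}$ of dimension $2g$. This must be the standard representation. The image of that subgroup has open closure in $\pi_1(Z)$. So after replacing $Z$ by a cover, the space $\Hom_{\pi_1(Z)}(V_1,V_2)$ is a line, spanned by a symplectic similitude.

Descend $Z,f_1,f_2$ to a finitely generated subfield $k_0\subset k$. The Galois group of $k_0$ respects both Weil pairings, so it acts on this line by $\pm1$. After enlarging $k_0$ it acts trivially. Now \ref{ss:quoted}(g) gives a nonzero homomorphism $J_1\to J_2$ over $k(Z)$, which is an isogeny by \ref{ss:quoted}(d).
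\end{proof}

Let $\Omega$ be an algebraic closure of $k(Z)$. For any prime $q$, including $p$, put $T_qJ_i=\varprojlim J_i[q^n](\Omega)$.

\begin{lemma}\label{lem:lattice}
Let $\psi:J_1\to J_2$ be an isogeny over $k(Z)$. For every prime $q$, there is an $a\geq 0$ with $\psi(T_qJ_1)=q^aT_qJ_2$.
\end{lemma}

\begin{proof}
Use $f_1$ to regard $\Omega$ as an algebraic closure of $F=k(M_g)$. The generic curve has no automorphisms, so $C_1$ is defined over $F$. Let $w$ be a place of $\Omega$ above $\Delta_1$. Its center on $\Zb$ is the generic point of a divisor that has type $1$ for both maps, by Lemma \ref{lem:types}. So $J_i$ has good ordinary reduction $E_i\times B_i$ at $w$, where $E_i$ is an elliptic curve and $B_i$ is a generic Jacobian of dimension $g-1\geq2$. Projection to $E_i$ gives, through the specialization isomorphism, an idempotent $e_{i,w}$ of $T_qJ_i$.

The $B_i$ are simple, so the reduction of $\psi$ respects the product decompositions. Thus $\psi e_{1,w}=e_{2,w}\psi$, and the lattice $\psi^{-1}(T_qJ_2)\subset T_qJ_1\otimes\mathbb Q_q$ is stable under $e_{1,w}$. Now vary $w$ in its Galois orbit over $F$. By \ref{ss:quoted}(d), the lattice is stable under all conjugates of $e_{1,w}$ by $\Sp_{2g}(\ZZ_q)$ if $q\neq p$, and by $\GL_g(\ZZ_p)$ if $q=p$.

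It suffices to show that these conjugates generate the algebra $\End(T_qJ_1)$. For $q=p$ they include the matrices $E_{ii}$ and $E_{ii}+E_{ij}$, so this is clear. For $q\neq p$, choose a symplectic basis $a_i,b_i$. Let $e$ and $e'$ be the orthogonal projections onto the spans of $a_1,b_1$ and of $a_1+v,b_1$, where $v$ is orthogonal to $a_1$ and $b_1$. Both are conjugates of $e_{1,w}$, and
\[
(1-e)e'(x)=\langle x,b_1\rangle v.
\]
In this way we obtain every matrix unit between two different planes $\langle a_i,b_i\rangle$. These generate the full matrix algebra.
\end{proof}

\subsection{Theorem \ref{thm:tame} implies Theorem \ref{thm:royden}}\label{ss:proof-royden}
By Proposition \ref{prop:isogeny} and \ref{ss:quoted}(d), the group $\Hom_\Omega(J_1,J_2)$ is infinite cyclic. Let $\psi$ be a generator. It is defined over $k(Z)$ because a nonzero multiple is. As $\psi$ is not divisible by any prime, Lemma \ref{lem:lattice} shows that its degree is a power of $p$.

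Apply the lemma at $q=p$ to $\psi$ and, exchanging $f_1$ and $f_2$, to the dual isogeny $\psi^\vee:J_2\to J_1$. The kernels of $\psi$ and $\psi^\vee$ are Cartier dual, and $J_1$ is ordinary. So over $\Omega$ we find
\[
\ker\psi\simeq(\ZZ/p^a\ZZ)^g\times\mu_{p^b}^g
\]
for some $a,b\geq0$. Since $\psi$ is not divisible by $p$, one of $a,b$ vanishes. After exchanging $f_1$ and $f_2$ if necessary, we may assume $a=0$. Then $J_2$ is isomorphic to the Frobenius twist $J_1^{(p^b)}$. Its principal polarization is unique, so Torelli's theorem gives $C_2\simeq C_1^{(p^b)}$ over $\Omega$. If $b>0$, the map $Z\to M_g$ induced by $f_2$ would have zero differential, although it is generically \'etale. Hence $C_1\simeq C_2$ over $\Omega$.

Return to the original stack $Z$, which is smooth and connected. The stack $\operatorname{Isom}_Z(C_1,C_2)$ is finite and unramified over $Z$ \cite[Theorem 1.11]{DM}. Its geometric generic fiber is a single point. The closure of the generic fiber is finite and birational over $Z$, and so is a section. \qed

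\subsection{Deducing Corollary \ref{cor:main}}
For (1), let $f:M_g[N]\to\M$ be the natural cover and let $\varphi$ be an automorphism of $M_g[N]$. By Theorem \ref{thm:royden} we have $f\varphi\simeq f$, so $\varphi$ is a deck transformation.

For (2), let $U\subset M_g$ be the locus of curves without automorphisms. Its complement has codimension at least $2$ for $g\geq4$ \cite{Lon}. Let $\varphi$ be an automorphism of $M_g$. Let $Z$ be the normalization of a dominant component of the fiber product of the map $M_g[\ell]\to M_g$ with its composite with $\varphi$. The two projections $Z\to M_g[\ell]$ are finite, and they are \'etale at points over $U\cap\varphi^{-1}(U)$. By purity of the branch locus they are \'etale. Theorem \ref{thm:royden} then gives $\varphi=\mathrm{id}$.

For (3), pull a connected cover of $M_g$ back to $\M$. The automorphisms of every curve act trivially on the fibers of the resulting cover. By Theorem \ref{thm:tame}, it lifts to the Witt ring $W$. Choose a smooth curve $C$ of genus $g$ with a nontrivial automorphism $\sigma$ of order prime to $p$ that is not a hyperelliptic involution. One can use a cyclic triple cover of $\mathbb P^1$ if $p\neq3$, and a double cover of an elliptic curve if $p=3$. The pair $(C,\sigma)$ lifts to $W$, and $\sigma$ still acts trivially on the fiber of the lifted cover. The corresponding periodic mapping class normally generates $\Mod_g$, by \cite[Theorem 1.1]{LM}. So $\Mod_g$ acts trivially on the fiber. It also acts transitively, so the cover has degree $1$. \qed

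\section{Covers of a punctured negative line bundle}\label{sec:bundle}

Here we prove the local input for Theorem \ref{thm:tame}: a cover of the punctured formal neighborhood of the zero section in a negative line bundle is tame.

\begin{notation}\label{not:R}
Let $B$ be a smooth projective connected curve over $k$, with generic point $\eta$ and function field $K$. Let $L$ be a line bundle on $B$. For a point $v\in B$, put $R_v=\prod_{n\geq0}L_v^{\otimes n}$, where $L_v$ is the stalk. A generator $t$ of $L_v$ identifies $R_v$ with $\OO_{B,v}[[t]]$. Put $R_v^\circ=R_v[1/t]$, so that $R_\eta^\circ\simeq K((t))$.
\end{notation}

\begin{proposition}\label{prop:negative}
Suppose $\deg L>0$. Let $A$ be a finite \'etale $R_\eta^\circ$-algebra. Assume that, for each closed point $v\in B$, it is the base change of a finite \'etale $R_v^\circ$-algebra $A_v$. Then $A$ is tame, and so is each fiber $A_v\otimes_{R_v^\circ}k((t))$.
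\end{proposition}

\begin{proof}
The statement about fibers follows from tameness of $A$, by Abhyankar's lemma for $R_v$. To prove that $A$ is tame, we may replace $B$ by its normalization in a finite extension of $K$. By Remark \ref{rem:residue}, we may then assume $A=\prod_iK((s_i))$.

Let $t$ be a generator of $L_\eta$. In the $i$th factor, write
\[
t=a_is_i^{e_i}+\cdots,\qquad \frac{dt}{ds_i}=b_is_i^{d_i}+\cdots,\qquad a_i,b_i\in K^\times.
\]
The derivative is nonzero because $A$ is \'etale. The integer $\sigma_i=d_i+1-e_i$ is nonnegative, and it vanishes exactly when $p\nmid e_i$. Put $\sigma=\sum_i\sigma_i$ and
\[
\theta=\Bigl(\prod_i a_i^{d_i+1}b_i^{-e_i}\Bigr)\,t^{-\sigma}.
\]
Replacing $t$ by $ut$, with $u\in K^\times$, multiplies each $a_i$ and $b_i$ by $u$. So $\theta$ is a nonzero rational section of $L^{-\sigma}$ that does not depend on $t$. We will show that it is regular. Since $\deg L>0$, this forces $\sigma=0$, as required.

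Fix a closed point $v$ and take $t$ to generate $L_v$. Let $P$ be the integral closure of $R_v$ in $A_v$. It is a finite reflexive module over the two dimensional regular local ring $R_v$, so it is free. The completion of $R_v$ at the prime $(t)$ is $K[[t]]$, so
\[
P\otimes_{R_v}K[[t]]=\prod_iK[[s_i]].
\]
For $x\in P$, let $x_i(0)\in K$ be the constant term of its $i$th component. This element is integral over $\OO_{B,v}$, and hence lies in $\OO_{B,v}$. We obtain an $R_v$-linear map
\[
P\longrightarrow\OO_{B,v}=R_v/(t),\qquad x\longmapsto\sum_ix_i(0).
\]
As $P$ is free, it lifts to an $R_v$-linear map $P\to R_v$. As $A_v$ is \'etale over $R_v^\circ$, the lift has the form $x\mapsto\Tr(fx)$ for some $f\in A_v$.

Residues are compatible with traces. So for all $x\in\prod_iK[[s_i]]$ we have
\[
\sum_i\operatorname{Res}_{s_i=0}\Bigl(fx\,\frac{dt}{t}\Bigr)=\operatorname{Res}_{t=0}\Bigl(\Tr(fx)\,\frac{dt}{t}\Bigr)=\sum_ix_i(0).
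\]
Thus $f\,dt/t-ds_i/s_i$ is regular in the $i$th factor, and there
\[
f=(a_i/b_i)\,s_i^{-\sigma_i}+\cdots.
\]
The norm of $s_i$ from $K((s_i))$ to $K((t))$ has leading term $\pm t/a_i$. The norm of $f$ therefore has leading term
\[
\pm\prod_i(a_i/b_i)^{e_i}(t/a_i)^{-\sigma_i}=\pm\theta.
\]
But $f\in A_v$, so its norm lies in $\OO_{B,v}((t))$. Hence $\theta$ is regular at $v$.
\end{proof}

\section{Families of arcs in $\Mb$}\label{sec:arcs}

It remains to prove Theorem \ref{thm:tame}. We will place each arc transverse to the boundary in a family to which Proposition \ref{prop:negative} applies. Lemma \ref{lem:test} supplies the base of the family, and Lemma \ref{lem:spread} constructs the family.

\begin{notation}
Fix a boundary divisor $\Delta_h$. If $h\geq1$, let $\mathscr U\subset\Mb$ be the open substack of curves that are smooth or have a single node, of type $h$. Put $D=\Delta_h\cap\mathscr U$ and $D'=\emptyset$. If $h=0$, let $\mathscr U$ consist of the curves with at most one node of type $0$, at most one of type $1$, and no others. Put $D=\Delta_0\cap\mathscr U$ and $D'=\Delta_1\cap\mathscr U$. In both cases $D$ and $D'$ are smooth and meet transversally. Let $\mathscr T=T_{\mathscr U}(-\log(D+D'))$.

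Call a vector bundle on a smooth projective curve \emph{good} if it has a filtration whose graded pieces are line bundles, each trivial or of positive degree. Finite pullbacks of good bundles are good.
\end{notation}

\begin{lemma}\label{lem:test}
Every $k$-point of $D\setminus D'$ lies in the image of a morphism $\phi:B\to D$ from a smooth projective connected curve, such that $L=\phi^*\OO(-D)$ has positive degree and $\phi^*\mathscr T\otimes L$ is good.
\end{lemma}

\begin{proof}
The given curve is obtained by gluing two points $x,y$ of its normalization. If $h\geq1$, choose the labels so that $x$ lies on a component $B$ of genus at least $2$. This is possible since $g\geq3$. If $h=0$, let $B$ be the whole normalization. Define $\phi$ by letting $x$ move on $B$ and keeping everything else fixed. When $h=0$ and $x$ reaches $y$, the stable limit is $B$ with a nodal tail of genus $1$, which lies in $D\cap D'$. Put $\Sigma=0$ if $h\geq1$, and $\Sigma=y$ if $h=0$.

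The map $\phi$ factors through the gluing map from
\[
\mathscr N=\overline{\mathscr M}_{h,1}\times\overline{\mathscr M}_{g-h,1}\qquad\text{or}\qquad\mathscr N=\overline{\mathscr M}_{g-1,2},
\]
which is \'etale over $D$. The curve $B$ is a fiber of the map that forgets $x$. The residue along $D$ and the forgetful map give exact sequences
\begin{gather*}
0\to\Omega_{\mathscr N}(\log)|_B\to\phi^*\mathscr T^\vee\to\OO_B\to0,\\
0\to\OO_B^{\oplus(3g-5)}\to\Omega_{\mathscr N}(\log)|_B\to\omega_B(\Sigma)\to0.
\end{gather*}
So $\phi^*\mathscr T$ has a filtration with one graded piece $\omega_B(\Sigma)^{-1}$ and all others trivial.

The conormal bundle of $D$ is the tensor product of the cotangent lines at $x$ and $y$. These restrict on $B$ to $\omega_B(\Sigma)$ and $\OO_B(\Sigma)$. Thus $L=\omega_B(2\Sigma)$ has positive degree. The graded pieces of $\phi^*\mathscr T\otimes L$ are $\OO_B(\Sigma)$ and copies of $L$.
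\end{proof}

The next lemma is a pointed form of the familiar fact that finite morphisms kill coherent cohomology in characteristic $p$. The curves in it are smooth, projective and connected.

\begin{lemma}\label{lem:kill}
Let $\mathscr E$ be a good bundle on $B$, let $b\in B(k)$, and let $\xi\in H^1(B,\mathscr E(-b))$. There is a finite morphism of pointed curves $\pi:(B',b')\to(B,b)$ such that $\xi$ maps to zero in $H^1(B',(\pi^*\mathscr E)(-b'))$.
\end{lemma}

\begin{proof}
By induction on the filtration, we may assume that $\mathscr E$ is a line bundle. If it has positive degree, take $\pi$ to be a high power of Frobenius. This multiplies the degree and preserves the genus, so the whole group vanishes.

If $\mathscr E$ is trivial, then $H^1(B,\OO_B(-b))=H^1(B,\OO_B)$, and likewise on $B'$. This group comes from $H^1(J,\OO_J)$, where $J$ is the Jacobian of $B$. Multiplication by $p$ on $J$ acts on it by zero. So we may take $B'$ to be the normalization of a reduced component of the pullback of $[p]:J\to J$ to $B$.
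\end{proof}

A \emph{transverse arc} is a $k$-morphism $\gamma:\Spec k[[t]]\to\mathscr U\setminus D'$ such that $\gamma^*D$ is the divisor of $t$.

\begin{lemma}\label{lem:spread}
Let $\gamma$ be a transverse arc and let $m\geq1$. There exist a smooth projective connected curve $B$, a point $b\in B(k)$, a line bundle $L$ of positive degree, an effective divisor $\Sigma$ on $B$ divisible by $m$, and compatible morphisms
\[
\Phi_v:\Spec R_v\to\mathscr U\qquad(v\in B),
\]
with $R_v$ as in Notation \ref{not:R}, such that:
\begin{enumerate}
\item $\Phi_v^*D$ is the divisor of $t$, and $\Phi_v^*D'$ is the pullback of $\Sigma$;
\item $b\notin\Sigma$, and the restriction of $\Phi_b$ to the fiber over $b$ is $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\phi:B\to D$ as in Lemma \ref{lem:test}, with a point $b$ and an isomorphism $\phi(b)\simeq\gamma(0)$. Put $L=\phi^*\OO(-D)$ and $\Sigma=\phi^*D'$. We are free to pull all these data back along a finite morphism of pointed curves. In particular, we may assume that $m$ divides $\Sigma$.

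Let $S=\Spec_B\bigoplus_{n\geq0}L^n$, and let $S_n$ be the $n$th infinitesimal neighborhood of its zero section $S_0=B$. The parameter of $\gamma$ gives a basis of the fiber of $L$ at $b$. It thus identifies the completed fiber of $S$ over $b$ with the source of $\gamma$.

Let $\mathscr A=[\mathbb A^1/\mathbb G_m]^2$ be the stack classifying two line bundles, each with a section. The divisors $D,D'$ define a smooth morphism $\mathscr U\to\mathscr A$ with relative tangent bundle $\mathscr T$. The zero section and the pullback of $\Sigma$ define a morphism $S\to\mathscr A$. Both $\phi$ and $\gamma$ are then morphisms over $\mathscr A$. We extend $\phi$ successively to $\mathscr A$-morphisms $S_n\to\mathscr U$ that agree with $\gamma$ on the fiber over $b$.

Suppose the extension to $S_{n-1}$ is given. The ideal of $S_{n-1}$ in $S_n$ is $L^n$. By smoothness, extensions to $S_n$ exist locally on $B$ and form a torsor under $\phi^*\mathscr T\otimes L^n$. They have no automorphisms, as $\mathscr U$ is Deligne--Mumford. Those that agree with $\gamma$ form a torsor under $\phi^*\mathscr T\otimes L^n(-b)$. The obstruction to a global extension is therefore a class in
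\begin{equation}\label{eq:obs}
H^1\bigl(B,\phi^*\mathscr T\otimes L^n(-b)\bigr),
\end{equation}
and it is compatible with pointed base change.

For $n=1$, Lemma \ref{lem:kill} kills this class after a finite base change, and we choose an extension to $S_1$. Then make one further base change, by a power of Frobenius, so that $\deg L\geq2g(B)$. For every $n\geq2$, the bundle in \eqref{eq:obs} is now filtered by line bundles of degree at least $2g(B)-1$. So all the remaining obstruction groups vanish.

We obtain compatible morphisms $S_n\to\mathscr U$ for all $n$. Localize them at $v$ and apply Grothendieck's existence theorem to the resulting formal stable curve. This gives the morphisms $\Phi_v$. Property (1) holds because they are morphisms over $\mathscr A$, and (2) holds by construction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tame}}
Let $Z\to\M$ be a cover. We treat the divisors $\Delta_h$ with $h\geq1$ first, and $\Delta_0$ last. So at each stage we may assume that $Z$ is tame along $D'$, with ramification indices dividing some $m$ prime to $p$.

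The completed local ring of an \'etale chart at a generic point of $D$ is isomorphic to $\kappa[[t]]$ as a $k$-algebra, where $\kappa$ is the residue field. By Remark \ref{rem:residue}, it suffices to prove tameness over $\overline\kappa((t))$. After extending the ground field from $k$ to $\overline\kappa$, we are reduced to showing that $\gamma^*Z$ is tame for every transverse arc $\gamma$.

Apply Lemma \ref{lem:spread} to $\gamma$ and $m$. For $v\notin\Sigma$, including $v=\eta$, the map $\Phi_v$ sends $\Spec R_v^\circ$ into $\M$. So $Z$ pulls back to a finite \'etale $R_v^\circ$-algebra $A_v$.

For $v\in\Sigma$, let $u$ be a uniformizer at $v$. Then $Z$ pulls back to a cover of $\Spec R_v^\circ[1/u]$. The point $u=0$ of the Dedekind scheme $\Spec R_v^\circ$ maps to $D'\setminus D$, and the equation of $D'$ vanishes there to an order divisible by $m$. By Abhyankar's lemma along $D'$, this cover is unramified at $u=0$. So it too extends to a finite \'etale $R_v^\circ$-algebra $A_v$.

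All the $A_v$ have base change $A_\eta$ over $R_\eta^\circ$, and $\deg L>0$. By Proposition \ref{prop:negative}, the fiber of $A_b$ is tame. This fiber is $\gamma^*Z$. Hence $\pi_1(\M)=\pi_1^t(\M)$, and the last assertion of the theorem follows from Proposition \ref{prop:sp}. \qed

\end{document}
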